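\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[subsection]
\newtheorem{example}[definition]{Example}
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\bO}{\breve{\mathcal O}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
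\newcommand{\fn}{\mathfrak n}
\newcommand{\tL}{\widetilde L}
\newcommand{\tV}{\widetilde V}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}

\title{Regular integral models of unitary Shimura varieties of deep level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a CM extension $E/F$, we construct regular integral models of the unitary Shimura varieties of signature $(n-1,1)$ with arbitrarily deep congruence level at split, inert and tamely ramified primes where the reflex field is unramified over $E$. On these models the closure of every special cycle has regular branches. If $E$ is Galois over $\Q$ and $E/F$ is unramified above $2$, we obtain regular models over $\cO_E$ for a cofinal family of levels, and they are proper when $F\neq\Q$. The proof combines first order deformation theory with Raynaud's classification of finite group schemes.
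\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Arithmetic intersection theory on a Shimura variety requires a regular integral model, and applications to automorphic forms require arbitrarily deep level. For unitary groups of signature $(n-1,1)$ attached to a CM extension $E/F$, both requirements can be met at places which split in $E$ by using Drinfeld level structures \cite{Dri74,KM85,HT01,RSZ20}.

At non-split places the known regular models mostly have parahoric level. At inert places the parahoric models are semistable \cite[Remark 5.10]{RSZ21}. At odd ramified places, regular models of maximal parahoric level are due to Kr\"amer \cite{Kra03}, Pappas--Rapoport \cite{PR09}, Zachos--Zhao \cite{ZZ24} and He--Luo--Shi \cite{HLS24}, among others. Integral models of $\Gamma_1(p)$-type are studied in \cite{PR26}.

One family of deep levels is reached by difference divisors on hyperspecial Rapoport--Zink spaces. For odd $p$ their regularity was proved by Terstiege over $\Q_p$ \cite{Ter13} and by Zhu over any $p$-adic field \cite{Zhu23}. The corresponding level subgroups all contain a hyperspecial subgroup of a unitary group in $n-1$ variables, so they are far from cofinal. For $n\le3$ one can also appeal to general resolution of singularities \cite{CP19}. For $n\ge4$, as far as we know, it has been open whether regular models exist for a cofinal family of levels at a non-split place. We construct such models for all $n$.

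\subsection{Main results}
Let $E$ be a CM field with maximal totally real subfield $F$. Fix a CM type $\Phi$ and an embedding $\tau:E\to\mathbb C$ with $\tau\notin\Phi$. Let $V$ be an $E/F$-hermitian space of dimension $n\ge1$, of signature $(n-1,1)$ at $\tau|_F$ and positive definite at the other real places. Put $G=\mathrm{Res}_{F/\Q}\mathrm U(V)$. Let $E'$ be the compositum of $\tau(E)$ and the reflex field of $\Phi$. We regard $E$ as a subfield of $E'$ through $\tau$.

For a compact open subgroup $K\subset G(\A_f)$, let $M_K$ be the Shimura variety of Rapoport--Smithling--Zhang over $E'$. It parametrizes pairs of abelian varieties $(A_0,A)$ with additional structure (\S\ref{ss:sh}). A totally positive definite subspace $V_+\subset V$ and an element $g\in G(\A_f)$ define a special cycle $Z(V_+,g)\to M_K$ of codimension $\dim V_+$.

A \emph{model} of $M_K$ over $\cO_{E'}$, or over a localization of it, is a flat separated Deligne--Mumford stack of finite type with generic fiber $M_K$. We call it \emph{complete} if, for every discrete valuation ring $\cO'$ flat over the base, a point of $M_K$ over $\mathrm{Frac}\,\cO'$ extends to $\cO'$ as soon as $A_0$ and $A$ have good reduction. If $F\ne\Q$, a complete model is proper (Lemma \ref{proper}).

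Let $L\subset V$ be an $\cO_E$-lattice contained in its dual $L^*$ for the form $\mathrm{Tr}_{E/F}(\cdot,\cdot)$. For a nonzero ideal $\fn\subset\cO_F$ put
\[
K(L,\fn)=\{g\in G(\A_f):\ g\widehat L=\widehat L,\ (g-1)\widehat L^*\subset\fn\widehat L\}.
\]
As $\fn$ varies, these groups form a basis of neighborhoods of $1$.

Let $\nu$ be a prime of $E'$, lying over $w$, $v$, $p$ in $E$, $F$, $\Q$ respectively. We impose two conditions.
\begin{itemize}
\item[(H1)] The extension $E'_\nu/E_w$ is unramified.
\item[(H2)] If $v$ ramifies in $E$, then $p\neq2$.
\end{itemize}
There is no condition on $F_v/\Q_p$. Both conditions hold when $p$ is unramified in $E$, including $p=2$.

\begin{theorem}\label{local}
Assume \textup{(H1)} and \textup{(H2)}. Let $\fn$ be divisible by $v$, and let $K=K(L,\fn)_pK^p$ with $K^p\subset G(\A_f^p)$ neat. Then $M_K$ has a complete model $\cY$ over $\cO_{E',(\nu)}$ with the following properties.
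\begin{itemize}
\item[(i)] The stack $\cY$ is regular.
\item[(ii)] For every special cycle $Z(V_+,g)$, the normalization of $\cY$ in $Z(V_+,g)$ is regular, and it is finite and unramified over $\cY$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{global}
Assume that $E/F$ is unramified above $2$. Assume also that $E$ is Galois over $\Q$, or that $\Phi$ is induced from an imaginary quadratic subfield, so that $E'=E$. For every $L$ there is an integer $m_0\ge 1$ such that, for each positive multiple $m$ of $m_0$, the Shimura variety $M_{K(L,m\cO_F)}$ has a regular complete model over $\cO_E$. If $F\neq\Q$, this model is proper.
\end{theorem}

\begin{example}
\begin{itemize}
\item[(a)] If $p$ is unramified in $E$ and $L$ is self-dual at $p$, then $K(L,p^k\cO_F)_p$ is the principal congruence subgroup of level $p^k$. Theorem \ref{local} applies for all $k\ge1$.
\item[(b)] Theorem \ref{global} applies to $E=\Q(\zeta_M)$ for every odd $M\ge3$.
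\end{itemize}
\end{example}

\begin{remark}
We do not treat primes where (H1) or (H2) fails, and for $F=\Q$ we do not compactify. The models are constructed one level at a time; we do not claim that the transition maps extend to them.
\end{remark}

\subsection{Strategy and novelty of the proof}
We realize $M_K$ as a special cycle for a larger space $V\oplus W$ of dimension $N=n+r$, and take its closure in a moduli space of complete chains of isogenies
\[
B_0\to B_1\to\cdots\to B_N=B_0.
\]
The maximal ideal $\fm$ of a complete local ring of the closure has $N$ generators $t_1,\dots,t_N$, one for each isogeny. For exactly $r$ indices $j$, a vector of $W$ gives a homomorphism from a torsion subgroup of $A_0$ to $\ker(B_{j-1}\to B_j)$ which is generically an isomorphism. Comparing the Raynaud parameters of the two groups shows that $t_j$ is redundant. This leaves $n$ generators in a ring of dimension $n$.

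The comparison involves only group schemes killed by $p$, however deep the level is. It also does not use regularity or flatness of the ambient space, and this allows us to include the ramified places.

Several ingredients have earlier sources. Madapusi Pera constructed models of bad level as special cycles in larger orthogonal Shimura varieties \cite{Mad16}. Bounding the number of generators of $\fm$ by a deformation argument goes back to \cite{Dri74,KM85}. The technique of determining equations of special cycles only modulo $\fm^2$, by Grothendieck--Messing theory, is used in \cite{Zhu23}. Oort--Tate and Raynaud parameters are used for $\Gamma_1(p)$-level in \cite{Pap95,HR12}. The line bundles in Definition \ref{def:H}(e) are a variant of the splitting data of \cite{Kra03,HLS24}.

\subsection{Applications}
\subsubsection{Arithmetic intersection theory}
When $F\ne\Q$, Theorem \ref{global} supplies, for a cofinal family of levels, the regular proper models which are assumed in the theories of Gillet--Soul\'e \cite{GS90} and Beilinson \cite{Bei87}. Their coarse moduli spaces are regular as well (Remark \ref{coarse}).

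\subsubsection{Singularities of special cycles}
By Theorem \ref{local}(ii), every formal branch of the Zariski closure in $\cY$ of every special cycle is regular, in all codimensions. The same holds on a semistable model of Iwahori level at an inert place (Remark \ref{iwahori}).

\subsection{The structure of the paper}
The models are defined in \S\ref{s:models}. In \S\ref{s:def} we describe the Hodge filtrations over their complete local rings, and in \S\ref{s:eq} we derive the relations imposed by special homomorphisms. In \S\ref{s:reg} we prove a general regularity statement (Theorem \ref{main}) and deduce Theorems \ref{local} and \ref{global}.

\subsection{Notations}
We fix a prime $\nu$ satisfying (H1) and (H2). The words split, inert and ramified refer to the behavior of $v$ in $E$. Let $q=p^f$ be the cardinality of the residue field $k_w$ of $w$. Let $\varpi$ generate the maximal ideal given by $w$ in the principal ideal domain $\cO_{(p)}=\cO_E\otimes\Z_{(p)}$.

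Let $\FF$ be an algebraic closure of the residue field of $\nu$, and let $\bO$ be the completed strict henselization of $\cO_{E',(\nu)}$. By (H1), the element $\pi=\tau(\varpi)$ is a uniformizer of $\bO$. We fix an extension of $\nu$ to $\overline\Q$. The hermitian dual of a lattice is denoted by $\vee$. We write $a\sim b$ if $a$ and $b$ differ by a unit factor.

\section{Special cycles and their integral models}\label{s:models}

\subsection{Unitary Shimura varieties}\label{ss:sh}
We recall the moduli problem from \cite[\S3.2]{RSZ20} and \cite[\S3]{RSZ21}. There is a stack $\cM_0$, finite and \'etale over $\cO_{E'}$, which classifies triples $(A_0,\iota_0,\lambda_0)$ in a fixed similarity class. Here $A_0$ is an abelian scheme with complex multiplication $\iota_0$ by $\cO_E$ of type $\Phi$. The polarization $\lambda_0$ induces complex conjugation on $\cO_E$, and its kernel is $A_0[\mathfrak b]$ for a fixed ideal $\mathfrak b\subset\cO_F$.

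The stack $M_K=M_K(V)$ over $E'$ classifies a point of $\cM_0$ together with a quadruple $(A,\iota,\lambda,\bar\eta)$ up to quasi-isogeny, where
\begin{itemize}
\item[$\bullet$] $A$ is an abelian scheme with an action $\iota$ of $E$ and a quasi-polarization $\lambda$ which induces complex conjugation on $E$;
\item[$\bullet$] the multiplicity of an embedding in $\Lie A$ is $1$ for $\tau$, $n-1$ for $\bar\tau$, $n$ for the other elements of $\Phi$, and $0$ for the remaining ones;
\item[$\bullet$] $\bar\eta$ is a $\pi_1$-invariant $K$-orbit of isometries $\Hom_{E\otimes\A_f}(\widehat VA_0,\widehat VA)\simeq V\otimes\A_f$, where $\widehat V$ denotes the rational Tate module and $(x,y)=\lambda_0^{-1}y^\vee\lambda x$.
\end{itemize}
It is smooth of pure dimension $n-1$ over $E'$.

Let $V_+\subset V$ be totally positive definite with orthogonal complement $V'$, and let $K'=gKg^{-1}\cap\mathrm U(V')(F\otimes\A_f)$. The special cycle $Z(V_+,g)$ is $M_{K'}(V')$, mapped to $M_K$ by $A'\mapsto A'\times(A_0\otimes_EV_+)$ with the level structure translated by $g$.

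\begin{lemma}\label{proper}
If $F\neq\Q$, every complete model of $M_K$ is proper.
\end{lemma}
\begin{proof}
The generic fiber is dense, so by the valuative criterion it is enough to see that $A_0$ and $A$ have potentially good reduction. For $A_0$ this follows from complex multiplication. Suppose that the semistable reduction of $A$ has a nonzero toric part. Its rational cocharacter group is a nonzero $E$-vector space. Hence every embedding of $E$ occurs in the Lie algebra of the torus in the Raynaud extension of $A$, and so in $\Lie A$. But some multiplicity is $0$ when $F\ne\Q$.
\end{proof}

\subsection{Lattice chains}\label{ss:chains}
Let $W$ be a totally positive definite hermitian space of dimension $r\ge0$. Put $\tV=V\oplus W$ and $N=n+r$. A \emph{chain} is an increasing sequence $(\tL_j)_{j\in\Z}$ of $\cO_{(p)}$-lattices in $\tV$ such that $\tL_{j-N}=\varpi\tL_j$ and each $\tL_j/\tL_{j-1}$ has length one. Put
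\[
\Lambda_j=\tL_j\cap W,\qquad J=\{j\in\Z:\Lambda_j\ne\Lambda_{j-1}\}.
\]
The set $J$ consists of exactly $r$ residue classes modulo $N$.

\begin{definition}\label{admissible}
A chain is \emph{admissible} if the following hold.
\begin{itemize}
\item[(1)] For each $j$, the lattice in $\tV_w$ dual to the completion $\tL_{j,\bar w}$ equals $\tL_{j^*,w}$ for some $j^*\in\Z$.
\item[(2)] In the ramified case, $N$ is even, $0^*$ is an odd multiple of $N$, and $1,\dots,N/2\in J$.
\end{itemize}
\end{definition}

In the non-split case we have $j^*=0^*-j$. Fix an admissible chain. After scaling it by a power of $p$, we may assume that $\tL_0\subset\tL_0^\vee$. We let $G$ act trivially on $W$. Until \S\ref{ss:proofs} we take $K=K_pK^p$, where $K^p$ is neat and
\[
K_p=\{g\in G(\Q_p):\ g(\tL_j\otimes\Z_p)=\tL_j\otimes\Z_p\text{ for all }j\}.
\]

\subsection{The integral model}
\begin{definition}\label{def:H}
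Let $\cH$ be the stack over $\cM_0\otimes\cO_{E',(\nu)}$ whose points over a scheme $S$ consist of the following data.
\begin{itemize}
\item[(a)] An $N$-periodic sequence of abelian schemes $B_j$ of dimension $N[F:\Q]$, up to prime-to-$p$ isogeny, with $\cO_{(p)}$-actions and $\cO_{(p)}$-linear isogenies $\alpha_j:B_{j-1}\to B_j$ of degree $q$. Any $N$ consecutive $\alpha_j$ compose to $\varpi$.
\item[(b)] A $\Z_{(p)}$-polarization $\lambda$ of $B_0$ inducing complex conjugation on $E$, whose degree has the same $p$-part as $\deg(\lambda_0)^N[\tL_0^\vee:\tL_0]$.
\item[(c)] An $\cO_{(p)}$-linear isometry $x:\Lambda_0\to\Hom_{\cO_E}(A_0,B_0)\otimes\Z_{(p)}$.
\item[(d)] A $\pi_1$-invariant $K^p$-orbit of isometries $\Hom_{E\otimes\A_f^p}(\widehat V^pA_0,\widehat V^pB_0)\simeq\tV\otimes\A_f^p$ under which $x$ becomes the inclusion of $\Lambda_0$.
\item[(e)] An $N$-periodic sequence of invertible quotients $\psi_j:H_1^{\mathrm{dR}}(B_j/S)\to\cL_j$ on which $\cO_E$ acts through $\tau$.
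\end{itemize}
\end{definition}

Choose a $K^p$-stable integral lattice in $\tV\otimes\A_f^p$. It singles out a polarized abelian scheme in the class of $B_0$, so it gives a morphism
\begin{equation}\label{siegel}
\cH\longrightarrow(\cM_0\otimes\cO_{E',(\nu)})\times\mathcal S,
\end{equation}
where $\mathcal S$ is a stack of polarized abelian schemes of fixed dimension and degree. This morphism is projective. Indeed, homomorphisms of bounded Rosati norm are parametrized by a finite unramified scheme (cf.\ \cite[\S2]{KR14}); this accounts for the action on $B_0$ and for (c). The datum (d) is finite \'etale. The chain is a flag of subgroup schemes of $B_0[p]$, and (e) is a point of a product of projective schemes. Since $K^p$ is neat, $\cH$ is representable over $\cM_0$.

Given a point of $M_K$, put $B=A\times(A_0\otimes_EW)$ with the product quasi-polarization. The level structure identifies $V_pB$ with $V_pA_0\otimes_E\tV$ up to $K_p$. Let $B_j$ be the abelian scheme with Tate module
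\begin{equation}\label{tate}
T_pB_j=T_pA_0\otimes_{\cO_{(p)}}\tL_j,
\end{equation}
and identify $B_j$ with $B_{j-N}$ by $\varpi$. Let $x$ be the tautological map, and let $\psi_j$ be the projection to the $\tau$-eigenspace of $\Lie B_j$. This defines a morphism $M_K\to\cH_{E'}$.

\begin{lemma}
The morphism $M_K\to\cH_{E'}$ is a closed immersion.
\end{lemma}
\begin{proof}
In $\cH_{E'}$ consider the locus where $\Lie B_0$ has the multiplicities of \S\ref{ss:sh} with $N$ in place of $n$, and where there is an isometry
\[
\Hom_{E\otimes\Q_p}(V_pA_0,V_pB_0)\simeq\tV\otimes\Q_p
\]
which is compatible with $x$ and gives \eqref{tate}. This locus is open and closed. Inside it, impose the closed condition that each $\psi_j$ is the projection to the $\tau$-eigenspace of $\Lie B_j$. On the resulting substack, the isometries above form one $K_p$-orbit. Taking the orthogonal complement of $A_0\otimes_EW$ in $B_0$ therefore gives an inverse to our morphism.
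\end{proof}

\begin{definition}
The model $\cY=\cY(W,\tL_\bullet)$ is the schematic closure of $M_K$ in $\cH$.
\end{definition}

It is flat over $\cO_{E',(\nu)}$. It is complete, because \eqref{siegel} is proper and $B_0$ is isogenous to $A\times A_0^r$.

\section{Deformation theory}\label{s:def}

\subsection{Preliminaries}\label{ss:prelim}
Fix a point $z\in\cY(\FF)$. Let $R$ be the completed strict local ring of $\cY$ at $z$, with maximal ideal $\fm$. It is a flat $\bO$-algebra of dimension $n$.

Flatness will be used in two ways. First, a submodule of a finite free $R$-module lies in a given direct summand if it does so after inverting $p$. Second, a quasi-homomorphism $p^{-c}u:X\to X'$ of $p$-divisible groups over $R$ is a homomorphism if it is one over $R[1/p]$, because then $u$ kills the flat group scheme $X[p^c]$.

Hence, by \eqref{tate}, for $y\in\Lambda_j$ the quasi-homomorphism $x_j(y):A_0\to B_j$ deduced from $x$ and the $\alpha$'s is a homomorphism. In the same way, Definition \ref{admissible}(1) shows that a suitable $F^\times$-multiple of $\lambda$ induces isomorphisms
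\begin{equation}\label{dual}
B_{j^*}[w^\infty]\simeq B_j[\bar w^\infty]^\vee.
\end{equation}

The ring $\cA=\cO_E\otimes_\Z R$ is a product of local rings $\cA^i$, indexed by the ring homomorphisms $i:\cO_E\to\FF$. We use the same superscript for the components of an $\cA$-module, and we write $[\varphi]$ for the reduction of an embedding $\varphi$ of $E$. If $\varpi_i$ is a uniformizer at the prime $\ker i$, then
\[
\cA^i=R[T]\Big/\prod_{[\varphi]=i}\bigl(T-\varphi(\varpi_i)\bigr),\qquad T=\varpi_i\otimes1.
\]
Let $\theta\in\cA$ be the element with components
\[
\theta^i=\prod_{[\varphi]=i,\ \varphi\in\Phi}\bigl(T-\varphi(\varpi_i)\bigr).
\]
These polynomials have coefficients in $\bO$, since $E'$ contains the reflex field of $\Phi$. They are monic, so $\theta\cA$ is a direct summand of the $R$-module $\cA$. Generically it is the sum of the eigenspaces for $\varphi\notin\Phi$. The annihilator of $\theta$ lies in the kernel of $\tau:\cA\to R$, because $\tau\notin\Phi$.

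\subsection{Hodge filtrations}\label{ss:hodge}
Put $D=H_1^{\mathrm{dR}}(A_0/R)$ and $D_j=H_1^{\mathrm{dR}}(B_j/R)$. Let $\cF_j=\ker(D_j\to\Lie B_j)$ be the Hodge filtration. Let $\mathbb D$ and $\mathbb D_j$ be the covariant Dieudonn\'e modules of $A_0$ and $B_j$ at $z$, with Verschiebung $\mathsf V$.

\begin{lemma}\label{free}
The $\cA$-modules $D$ and $D_j$ are free of ranks $1$ and $N$. If $i$ lies over $w$, then the cokernel of $\alpha_j:D^i_{j-1}\otimes\FF\to D^i_j\otimes\FF$ has dimension one, and the $\cA^i$-determinant of $\alpha_j:D^i_{j-1}\to D^i_j$ is a unit multiple of $\varpi$.
\end{lemma}
\begin{proof}
The module $\mathbb D_j$ is torsion free over $\cO_E\otimes W(\FF)$, where $W(\FF)$ is the ring of Witt vectors. This is a product of discrete valuation rings. Every component of $\mathbb D_j$ has rank $N$, as one sees from the ranks of the $D_j^i[1/p]$. So $D_j\otimes\FF$ is free over $\cO_E\otimes\FF$, and any lift of a basis is a basis of $D_j$. The same applies to $D$.

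The operator $\mathsf V$ permutes the $f$ components over $w$ cyclically, and the length of $(\mathbb D_j/\mathsf V\mathbb D_j)^i$ is independent of $j$. Hence the lengths of $\mathbb D_j^i/\mathbb D_{j-1}^i$ agree for all $i$ over $w$. Their sum is $f$, so each is $1$.

Choose $N$-periodically elements $u_j\in D^i_j$ which generate the cokernels. By Nakayama's lemma, the images of $u_{j-N+1},\dots,u_j$ form an $\cA^i$-basis of $D_j^i$. In these bases $\alpha_j$ is $\mathrm{diag}(\varpi,1,\dots,1)$ up to a permutation.
\end{proof}

Comparing generic fibers, we find that the Hodge filtration of $D$ is $\theta D$, that $\alpha_j$ induces a map $\cL_{j-1}\to\cL_j$, and that
\begin{equation}\label{vanish}
\psi_j\circ x_j(y)=0\qquad(y\in\Lambda_j).
\end{equation}
Trivialize the $\cL_j$ periodically and define $a_j\in R$ by $\psi_j\alpha_j=a_j\psi_{j-1}$. Then
\begin{equation}\label{product}
a_1a_2\cdots a_N=\pi.
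\end{equation}
In particular the $N$-periodic set $\Sigma=\{j:a_j\in\fm\}$ is not empty.

Put $\cF_j^-=\theta\cdot\ker\psi_j$. The annihilator of $\theta$ kills $\cL_j$, so multiplication by $\theta$ gives an isomorphism
\begin{equation}\label{Liso}
\cL_j\simeq\theta D_j/\cF_j^-.
\end{equation}
Thus $\cF_j^-$ is a direct summand of $D_j$. Generically, $\cF_j$ is the direct sum of $\cF_j^-$ and a line in the $\bar\tau$-eigenspace. Hence $\cF_j^-\subset\cF_j$, and
\[
\ell_j=\cF_j/\cF_j^-
\]
is a free $R$-module of rank one on which $\cO_E$ acts through $\bar\tau$. In particular
\begin{equation}\label{banal}
\cF_j^i=(\cF_j^-)^i\qquad\text{for }i\ne[\bar\tau].
\end{equation}
Let $b_j\in R$ represent the map $\ell_{j-1}\to\ell_j$ induced by $\alpha_j$. It is invertible in $R[1/p]$. In the split case $[\bar\tau]$ does not lie over $w$, and $b_j$ is a unit.

Finally, \eqref{dual} gives a perfect pairing
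\begin{equation}\label{pairing}
\langle\cdot,\cdot\rangle:D_{j^*}^{[\tau]}\times D_j^{[\bar\tau]}\longrightarrow R,
\end{equation}
under which the two Hodge filtrations are exact annihilators of each other. It is the restriction of the alternating form defined by a multiple of $\lambda$, and the adjoint of $c\in E$ is $\bar c$.

\subsection{First order deformations}
Let $\fa$ be an ideal with $\fm^2+(\pi)\subset\fa\subset\fm$, and put $\overline R=R/\fa$. This is an $\FF$-algebra whose maximal ideal has square zero. We give that ideal the trivial divided powers, which are nilpotent.

We use the following form of Grothendieck--Messing theory \cite[V.1.6]{Mes72}. Along a thickening with nilpotent divided powers on which $p$ is nilpotent, lifts of a $p$-divisible group correspond to lifts of its Hodge filtration in the value of its crystal. A homomorphism lifts if and only if it respects the lifted filtrations.

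The crystal gives isomorphisms
\[
D_j\otimes_R\overline R\simeq(D_j\otimes_R\FF)\otimes_\FF\overline R,
\]
and similarly for $D$. They are compatible with homomorphisms and with \eqref{pairing}. An element, submodule or quotient is \emph{constant modulo $\fa$} if, under these isomorphisms, its reduction comes from $\FF$ by extension of scalars.

\begin{lemma}\label{rigid}
If all $\psi_j$ and all $\cF_j$ are constant modulo $\fa$, then $\fa=\fm$.
\end{lemma}
\begin{proof}
By the theorems of Grothendieck--Messing and Serre--Tate, each $B_j\otimes\overline R$ is the trivial deformation of its special fiber. So is $A_0\otimes\overline R$, since $\cM_0$ is \'etale. Homomorphisms and prime-to-$p$ level structures lift in at most one way, and the $\psi_j$ are constant. Hence the $\overline R$-point of $\cH$ is the trivial deformation of $z$. Since $\cY$ is closed in $\cH$, the quotient map $R\to\overline R$ equals the composite $R\to\FF\to\overline R$.
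\end{proof}

\begin{lemma}\label{unram}
Suppose that all $\psi_j$ are constant modulo $\fa$. Then all $\cF_j^-$ are constant modulo $\fa$. In the split and inert cases, so are all $\cF_j$.
\end{lemma}
\begin{proof}
Modulo $\pi$ the element $\theta$ lies in $\cO_E\otimes\FF$, which proves the first claim. In the split and inert cases we have $[\tau]\neq[\bar\tau]$. By \eqref{banal} only $\cF_j^{[\bar\tau]}$ needs attention, and it is the annihilator of the constant submodule $\cF_{j^*}^{[\tau]}$.
\end{proof}

\section{Local equations of special cycles}\label{s:eq}

\subsection{Raynaud parameters}
Identify the set of homomorphisms $\cO_E\to\FF$ over $w$ with $\Z/f\Z$, by letting $i$ correspond to $[\tau]^{p^i}$. Then $[\tau]=0$. Also $[\bar\tau]=f/2$ in the inert case and $[\bar\tau]=0$ in the ramified case. Let $\chi_i:k_w^\times\to R^\times$ be the Teichm\"uller lift of the homomorphism $i$.

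We need the following result of Raynaud \cite[Proposition 1.2.2, Theorem 1.4.1, Corollary 1.5.1]{Ray74}, which applies because $R$ is strictly henselian and $R[1/p]\ne0$. Every finite flat $k_w$-vector space scheme $H$ of rank $q$ over $R$ has the form
\[
H=\Spec R[X_i:i\in\Z/f\Z]\big/\bigl(X_{i-1}^p-\delta_i(H)X_i\bigr),\qquad\delta_i(H)\in R.
\]
Here $X_i$ is a basis of the $\chi_i$-eigenspace of the augmentation ideal, and $\delta_i(H)$ divides $p$. It follows that the $i$-component of the conormal module $\omega_H$ of the zero section is $R/\delta_i(H)$.

We apply this to $H=A_0[w]$ and to the kernel $H_j$ of $\alpha_j$ on $p$-divisible groups. Let $\epsilon_i=1$ if $i=[\tau]$ and $\bar\epsilon_i=1$ if $i=[\bar\tau]$; otherwise let these numbers be $0$.

\begin{lemma}\label{delta}
For all $i\in\Z/f\Z$ we have $b_j^{\bar\epsilon_i}\,\delta_i(H_j)\sim a_j^{\epsilon_i}\,\delta_i(H)$.
\end{lemma}
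\begin{proof}
The module $\omega_{H_j}$ is the cokernel of the transpose of $\Lie\alpha_j$. Comparing Fitting ideals gives
\[
\delta_i(H_j)\sim\det\bigl(\alpha_j:(D_{j-1}/\cF_{j-1})^i\to(D_j/\cF_j)^i\bigr).
\]
Likewise $\delta_i(H)\sim\det(\varpi\mid\cA^i/\theta\cA^i)$. By Lemma \ref{free}, the latter is also the $R$-determinant of $\alpha_j$ on $(D_\bullet/\theta D_\bullet)^i$, up to a unit.

Now compute the determinant of $\alpha_j$ on $(D_\bullet/\cF_\bullet^-)^i$ in two ways. Using the submodule $\ell_\bullet^i$ gives the left side of the formula. Using the submodule $(\theta D_\bullet/\cF^-_\bullet)^i$ and \eqref{Liso} gives the right side.
\end{proof}

\subsection{The relation given by a special homomorphism}
Let $j\in J$ and $y\in\Lambda_j\setminus\Lambda_{j-1}$. Then $\varpi y\in\Lambda_{j-1}$, and
\begin{equation}\label{square}
\alpha_j\circ x_{j-1}(\varpi y)=x_j(y)\circ\varpi.
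\end{equation}
So $x_{j-1}(\varpi y)$ restricts to a $k_w$-linear homomorphism $h:H\to H_j$. By \eqref{tate} it is an isomorphism over $R[1/p]$. Hence $h^*X_i=\xi_iX_i$ with elements $\xi_i\in R$ which are invertible in $R[1/p]$. Put $\xi=\xi_0$.

\begin{proposition}\label{key}
With this notation,
\[
a_j\sim\begin{cases}\xi^{q-1}&\text{in the split case,}\\ b_j^{\sqrt q}\,\xi^{q-1}&\text{in the inert case,}\\ b_j\,\xi^{q-1}&\text{in the ramified case.}\end{cases}
\]
Moreover, the following hold.
\begin{itemize}
\item[(i)] If $j\notin\Sigma$, then $b_j$ is a unit and $D_j=\alpha_jD_{j-1}+x_j(y)D$.
\item[(ii)] If $j\in\Sigma$ and $q>2$, then $a_j\in\fm^2$. In the ramified case even $a_j\in b_j\fm^2$.
\end{itemize}
\end{proposition}
\begin{proof}
Pulling back the equations of $H_j$ gives $\xi_{i-1}^p\,\delta_i(H)=\delta_i(H_j)\,\xi_i$. By Lemma \ref{delta}, and since $\delta_i(H)$ is not a zero divisor,
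\begin{equation}\label{recursion}
b_j^{\bar\epsilon_i}\,\xi_{i-1}^p\sim a_j^{\epsilon_i}\,\xi_i.
\end{equation}
Apply this successively for $i=1,\dots,f$. We get $a_j\xi\sim b_j^{\,c}\xi^q$, where $c=0$, $p^{f/2}$, $1$ in the three cases. Cancelling $\xi$ proves the formula.

Suppose that all $\xi_i$ are units, so that $h$ is an isomorphism. By \eqref{square}, the map $\mathbb D/\varpi\mathbb D\to\mathbb D_j/\mathbb D_{j-1}$ induced by $x_j(y)$ is the map induced by $h$ on Dieudonn\'e modules. It is thus surjective, and Nakayama's lemma gives
\begin{equation}\label{generate}
D_j=\alpha_jD_{j-1}+x_j(y)D.
\end{equation}

If $a_j$ is a unit, then $\xi$ and $b_j$ are units. By \eqref{recursion} so are all $\xi_i$. This proves (i).

In the split and inert cases, (ii) is immediate from the formula, since all exponents are at least $2$. In the ramified case it suffices to prove that $\xi\in\fm$. If not, all $\xi_i\sim\xi^{p^i}$, $0\le i<f$, are units, and \eqref{generate} holds. Applying $\psi_j$ to \eqref{generate} and using \eqref{vanish} shows that $a_j$ is a unit, a contradiction.
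\end{proof}

\subsection{The ramified case}
At a ramified place, the data $\psi_j$ determine $\cF_j$ only up to the choice of a line in a module of rank two. Proposition \ref{key} removes this freedom.

\begin{lemma}\label{ram}
In the ramified case, if all $\psi_j$ are constant modulo $\fa$, then so are all $\cF_j$.
\end{lemma}
\begin{proof}
By \eqref{banal} and Lemma \ref{unram} we may restrict to the component $[\tau]=[\bar\tau]$, and we drop it from the notation. Let $\cF_j^+\subset D_j$ be the annihilator of $\cF^-_{j^*}$ under \eqref{pairing}. It is constant modulo $\fa$, and it contains both $\cF_j$ and $\theta D_j$ with corank one. Thus
\[
\cP_j=\cF_j^+/\cF_j^-
\]
is free of rank two, and each of $\cL_j$ and $\ell_j$ is a direct summand of it. We have $\cP_j=\cL_j\oplus\ell_j$ after inverting $p$, so $\alpha_j$ induces a map $\cP_{j-1}\to\cP_j$.

We must show that the line $\ell_j\subset\cP_j$ is constant modulo $\fa$. Since $j^*\equiv-j\pmod N$, duality reduces this to $0\le j\le N/2$. We use induction on $j$.

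\emph{The case $j=0$.} By (H2) and Definition \ref{admissible}(2), we have $\tL_{0^*,w}=\gamma\tL_{0,w}$ for some $\gamma$ with $\bar\gamma=-\gamma$. The form $\{u,u'\}=\langle\gamma u,u'\rangle$ on $D_0$ is symmetric, perfect and constant modulo $\fa$. It induces a perfect form on $\cP_0$ for which $\ell_0$ is isotropic. Modulo $\fa$, write a generator of $\ell_0$ as $u+\varepsilon u'$, where $u,u'$ is a constant basis and $\varepsilon\in\fm/\fa$. Then $\{u,u\}=0$, so $\{u,u'\}\in\FF^\times$. Isotropy gives $2\varepsilon\{u,u'\}=0$, hence $\varepsilon=0$.

Now let $1\le j\le N/2$, so that $j\in J$. Note that $q>2$ by (H2).

\emph{The case $j\notin\Sigma$.} By Proposition \ref{key}(i), $b_j$ is a unit. Hence $\ell_j=\alpha_j\ell_{j-1}$ is constant by induction.

\emph{The case $j\in\Sigma$.} Let $c$ and $c'$ represent the maps induced by $\alpha_j$ on $\cP_\bullet/\cL_\bullet$ and on $\cP_\bullet/\ell_\bullet$. Taking determinants on $\cP_\bullet$ gives $a_jc\sim b_jc'$. By Proposition \ref{key}(ii) we get $c'\in\fm^2$. Therefore
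\begin{equation}\label{image}
\alpha_j\cP_{j-1}\subset\ell_j+\fm^2\cP_j.
\end{equation}

We claim that $\alpha_j:\cP_{j-1}\otimes\FF\to\cP_j\otimes\FF$ is not zero. Since $R$ is flat over $\bO$, there is a local homomorphism from $R$ to a discrete valuation ring $\cO'$ of characteristic zero. Base change all modules to $\cO'$. Then $\alpha_j:D_{j-1}\to D_j$ is injective, and its cokernel is cyclic by Lemma \ref{free}. The submodules $\cF_\bullet^+$ are saturated and correspond to each other generically, so $\cF_j^+/\alpha_j\cF_{j-1}^+$ embeds in this cokernel. Its quotient $\cP_j/\alpha_j\cP_{j-1}$ is therefore cyclic. As $\cP_j$ has rank two, the claim follows.

Choose a constant element $u\in\cP_{j-1}\otimes\overline R$ such that $\alpha_ju$ is nonzero modulo $\fm$. Then $\alpha_ju$ is constant, and by \eqref{image} it generates $\ell_j\otimes\overline R$.
\end{proof}

\section{Regularity of the integral model}\label{s:reg}

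\subsection{Generators of the maximal ideal}
\begin{definition}
Let $j\notin\Sigma$. An element $e_j\in D_j^{[\tau]}$ is \emph{adapted} if it is constant modulo $\fm^2+(\pi)$, if $\psi_j(e_j)\in\fm$, and if $D_j^{[\tau]}=\alpha_jD_{j-1}^{[\tau]}+Re_j$.
\end{definition}

Adapted elements exist. Indeed, over $\FF$ the cokernel of $\alpha_j$ on this component is a line, and $\psi_j\alpha_j\neq0$. So some element of $\ker\psi_j$ generates the cokernel. Extend it constantly to $R/(\fm^2+(\pi))$ and lift it to $R$.

Choose adapted elements $N$-periodically, and put
\[
t_j=\begin{cases}a_j&\text{if }j\in\Sigma,\\ \psi_j(e_j)&\text{if }j\notin\Sigma.\end{cases}
\]

\begin{lemma}\label{generators}
For every choice of adapted elements, $\fm=(t_1,\dots,t_N)$.
\end{lemma}
\begin{proof}
Let $\fa=\fm^2+(t_1,\dots,t_N)$. It contains $\pi$ by \eqref{product}. We show that every $\psi_j$ is constant modulo $\fa$. All modules in this proof are $[\tau]$-components, reduced modulo $\fa$.

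If $j\in\Sigma$, then $\psi_j\alpha_j=0$. So $\psi_j$ factors through the cokernel of $\alpha_j$, which is constant and free of rank one by Lemma \ref{free}. Hence $\psi_j$ is this constant quotient.

If $j\notin\Sigma$, then $a_j$ is a unit and $\psi_j(e_j)=0$. Therefore
\[
\ker\psi_j=\alpha_j(\ker\psi_{j-1})+\overline Re_j,
\]
and $\psi_j$ is constant if $\psi_{j-1}$ is. As $\Sigma$ is periodic and not empty, induction shows that all $\psi_j$ are constant.

By Lemmas \ref{unram} and \ref{ram}, all $\cF_j$ are constant as well. Lemma \ref{rigid} gives $\fa=\fm$, and we conclude by Nakayama's lemma.
\end{proof}

Fix an $\cA^{[\tau]}$-generator $e$ of $D^{[\tau]}$ which is constant modulo $\fm^2+(\pi)$.

\begin{lemma}\label{zero}
For $j\in J\setminus\Sigma$ there is an adapted element $e_j$ with $t_j=0$.
\end{lemma}
\begin{proof}
Take $y\in\Lambda_j\setminus\Lambda_{j-1}$ and $e_j=x_j(y)e$. This element is constant modulo $\fm^2+(\pi)$. It generates the cokernel of $\alpha_j$ on the $[\tau]$-component, by Proposition \ref{key}(i) and Lemma \ref{free}. It is killed by $\psi_j$, by \eqref{vanish}.
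\end{proof}

\subsection{The case $q=2$}
This case is not covered by Proposition \ref{key}(ii). It occurs only when $v$ is split. Then $[\tau]$ is the only component over $w$, and in this subsection all modules denote their $[\tau]$-components. By \eqref{banal} we have $\cF_j=\theta\ker\psi_j$. Put $X=A_0[w^\infty]$ and $X_j=B_j[w^\infty]$.

\begin{lemma}\label{two}
Let $q=2$ and $s\in J\cap\Sigma$. Let $s'$ be the largest element of $\Sigma$ smaller than $s$. Then either $t_s\in\fm^2$, or there are an index $j\notin J$ with $s'<j<s$ and an adapted element $e_j$ such that $t_s\in\fm^2+(t_j)$.
\end{lemma}
\begin{proof}
Consider the pairs $(y,j)$ with $y\in\Lambda_s\setminus\Lambda_{s-1}$ and $j\ge s'-1$ such that the quasi-homomorphism $x_j(y):X\to X_j$ is a homomorphism over $\FF$. Choose one with $j$ minimal. By Proposition \ref{key}, applied to $s$ and $y$, we have $\xi\sim a_s\in\fm$. So $h=0$ over $\FF$, which means that $x_{s-1}(\varpi y)$ is divisible by $\varpi$ there. Hence $j\le s-1$.

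Give $\fm/\fm^2$ the trivial divided powers. Let $u\in D_j\otimes R/\fm^2$ be the image of $e$ under the map of crystals induced by $x_j(y)_\FF$. This homomorphism respects the Hodge filtrations over $\FF$, so $\psi_j(u)\in\fm$ by \eqref{Liso}. Consider the ideal
\[
I=\fm^2+\bigl(a_{s-1}\cdots a_{j+1}\,\psi_j(u)\bigr).
\]
Over $R/I$, the image of $u$ in $D_{s-1}$ is killed by $\psi_{s-1}$. So $x_{s-1}(y)_\FF$ carries $\theta D$ into $\cF_{s-1}$ over $R/I$, and it lifts to that ring. By uniqueness of lifts, $x_{s-1}(\varpi y)$ is divisible by $\varpi$ over $R/I$. Thus $h=0$ over $R/I$, and $t_s\sim\xi$ lies in $I$.

If $j=s'-1$, the product defining $I$ contains the factor $a_{s'}\in\fm$. Hence $t_s\in\fm^2$.

Suppose that $j\ge s'$. By minimality $x_j(y)\mathbb D\not\subset\mathbb D_{j-1}$, so $u$ generates the cokernel of $\alpha_j$. Since $\psi_j$ is surjective and $\psi_j(u)\in\fm$, the element $a_j$ is a unit. Hence $s'<j<s$. Any lift $e_j$ of $u$ is adapted, and $t_s\in I\subset\fm^2+(t_j)$.

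It remains to show that $j\notin J$. Otherwise pick $y'\in\Lambda_j\setminus\Lambda_{j-1}$. By the above and Proposition \ref{key}(i), both $x_j(y)$ and $x_j(y')$ induce isomorphisms of lines
\[
\mathbb D/\varpi\mathbb D\longrightarrow\mathbb D_j/\mathbb D_{j-1}.
\]
Let $d=\dim X$, which is the degree of $\theta^{[\tau]}$. The Hodge filtrations at $z$ show that $\mathsf V\mathbb D=\varpi^d\mathbb D$ and $\mathsf V\mathbb D_k\subset\varpi^d\mathbb D_k$ for all $k$. So the semilinear operator $\varpi^{-d}\mathsf V$ acts on both lines, is bijective on the first, and commutes with both isomorphisms. Their ratio is therefore fixed by Frobenius, so it lies in $\FF_2^\times=\{1\}$.

It follows that $x_{j-1}(y-y')$ is a homomorphism over $\FF$. Since $y-y'\in\Lambda_s\setminus\Lambda_{s-1}$, this contradicts the minimality of $j$.
\end{proof}

\subsection{Regularity for admissible chains}
\begin{theorem}\label{main}
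For every totally positive definite $W$ and every admissible chain $\tL_\bullet$ in $V\oplus W$, the model $\cY(W,\tL_\bullet)$ is regular.
\end{theorem}
\begin{proof}
The generic fiber is smooth, so it suffices to show that the ring $R$ is regular for each $z\in\cY(\FF)$. For $j\in J\setminus\Sigma$ choose $e_j$ as in Lemma \ref{zero}, so that $t_j=0$.

If $q>2$, then $t_s\in\fm^2$ for all $s\in J\cap\Sigma$ by Proposition \ref{key}(ii). If $q=2$, apply Lemma \ref{two} to each class $s$ of $J\cap\Sigma$ modulo $N$. The open intervals $(s',s)$ are disjoint modulo $N$, and the indices supplied by that lemma lie outside $J$. So all the required choices of adapted elements can be made at once.

In both cases every $t_s$ with $s\in J$ lies in $\fm^2+(t_j:j\notin J)$. By Lemma \ref{generators} and Nakayama's lemma,
\[
\fm=(t_j:\ 1\le j\le N,\ j\notin J).
\]
These are $N-r=n$ elements, and $\dim R=n$. Hence $R$ is regular.
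\end{proof}

\begin{corollary}\label{cycles}
The normalization of $\cY(W,\tL_\bullet)$ in any special cycle $Z(V_+,g)$ is regular, and it is finite and unramified over $\cY(W,\tL_\bullet)$.
\end{corollary}
\begin{proof}
By weak approximation, $G(\A_f)=G(\Q)G(\A_f^p)K_p$. After replacing $V_+$ by a $G(\Q)$-translate, we may assume that $g\in G(\A_f^p)$. Translation of the level structure by $g$ identifies the models for $K^p$ and $gK^pg^{-1}$, so we may assume that $g=1$.

Write $\tV=V'\oplus W'$ with $W'=V_+\oplus W$. The set $J$ can only grow when $W$ is replaced by $W'$, so the same chain is admissible for $W'$. Its stabilizer in $\mathrm U(V')(F\otimes\Q_p)$ is $K'_p$. By Theorem \ref{main}, the stack $\cY'=\cY(W',\tL_\bullet)$ is a regular flat model of $Z(V_+,1)$.

Restricting $x$ and enlarging the orbit of the level structure gives a morphism between the two stacks of Definition \ref{def:H}. It is finite and unramified, by the discussion after \eqref{siegel}, and it maps $\cY'$ to $\cY$. Since $\cY'$ is normal, flat over the base and finite over $\cY$, it is the normalization in question.
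\end{proof}

\begin{remark}\label{iwahori}
Take $W=0$ and $v$ inert, so that $K_v$ is an Iwahori subgroup. Then $t_1,\dots,t_n$ is a regular system of parameters and $\pi\sim\prod_{j\in\Sigma,\,1\le j\le n}t_j$. In this case Corollary \ref{cycles} concerns the special cycles on a semistable model.
\end{remark}

\subsection{Proof of the main results}\label{ss:proofs}
\begin{lemma}\label{double}
Let $\fn$ be divisible by $v$. There are a totally positive definite space $W$ of dimension $n$ and an admissible chain in $V\oplus W$ whose stabilizer in $G(\Q_p)$ is $K(L,\fn)_p$.
\end{lemma}
\begin{proof}
Diagonalize $V$, and approximate the negatives of the diagonal entries $p$-adically by totally positive elements of $F$. This gives a totally positive definite $W$ such that $\tV\otimes\Q_p$ is the sum of two copies of $V\otimes\Q_p$, with the form
\[
\bigl((x,y),(x',y')\bigr)=(x,x')-(y,y').
\]
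We describe $\cO_{(p)}$-lattices in $\tV$ by their completions. For $\cO_E\otimes\Z_p$-lattices $Q\subset P$ in $V\otimes\Q_p$ put
\[
\tL(P,Q)=\{(x,y):\ x\in P,\ x-y\in Q\}.
\]
This lattice is generated by the elements $(x,x)$ with $x\in P$ and $(0,y)$ with $y\in Q$. From this description we read off three facts.
\begin{itemize}
\item[$\bullet$] Its intersection with $W\otimes\Q_p$ is $0\oplus Q$.
\item[$\bullet$] Its dual is $\tL(Q^\vee,P^\vee)$.
\item[$\bullet$] Its stabilizer in $G(\Q_p)$ is $\{g:\ gP=P,\ (g-1)P\subset Q\}$.
\end{itemize}

Take $P=L^*\otimes\Z_p$ and $Q=\fn L\otimes\Z_p$, so that $Q\subset\varpi P$. Let $\mathfrak d$ be the different of $E/F$, and put $\mathfrak c=\fn^{-1}\mathfrak d$. Since $L^*=\mathfrak d^{-1}L^\vee$, we have $P^\vee=\mathfrak cQ$ and $Q^\vee=\mathfrak cP$. Choose flags with steps of length one,
\[
Q=Q_0\subset\cdots\subset Q_n=\varpi^{-1}Q,\qquad\varpi P=P_{-n}\subset\cdots\subset P_0=P,
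\]
where in the non-split case we take $P_{-s}=\mathfrak c^{-1}Q_s^\vee$. For $0\le s\le n$ put
\[
\tL_s=\tL(P,Q_s),\qquad\tL_{-s}=\tL(P_{-s},Q).
\]
Then $\tL_{-n}=\varpi\tL_n$, so these lattices extend to a chain with $N=2n$. Its set $J$ consists of the classes of $1,\dots,n$.

We have $\tL_0^\vee=\mathfrak c\tL_0$. In the split case this gives Definition \ref{admissible}(1), because $\tL_{j,\bar w}$ is independent of $j$. In the non-split case that condition follows from $\tL_s^\vee=\mathfrak c\tL_{-s}$. In the ramified case (H2) gives $\mathrm{ord}_w\mathfrak c=1-2\,\mathrm{ord}_v\fn$, which is odd, so Definition \ref{admissible}(2) holds.

The stabilizer of $\tL_0$ is $K(L,\fn)_p$. This group acts trivially on $P/Q$, so it stabilizes $\tL(P',Q')$ whenever $Q\subset Q'\subset P'\subset P$. Hence it stabilizes the whole chain.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Take $W$ and $\tL_\bullet$ from Lemma \ref{double}. Then $\cY(W,\tL_\bullet)$ is a complete model of $M_K$. Part (i) is Theorem \ref{main}, and part (ii) is Corollary \ref{cycles}.
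\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
Under the hypotheses, (H1) and (H2) hold at every prime. Let $m_0$ be a common multiple of $12$, the discriminant of $E$, the index $[L^*:L]$ and the norm of $\mathfrak b$. Let $m$ be a positive multiple of $m_0$, and put $K=K(L,m\cO_F)$.

Over $\cO_E[1/m]$ the data are unramified and the level is hyperspecial. The moduli problem therefore extends to a smooth model there \cite[\S5]{Kot92}. This model is complete, because polarizations, endomorphisms and level structures of order invertible on the base extend to abelian schemes over a discrete valuation ring.

Let $\nu$ lie over a prime $p$ dividing $m$. The group $K^p$ acts trivially on $L/3L$ if $p\ne3$, and on $L/4L$ if $p\ne2$, so it is neat. Theorem \ref{local} gives a regular complete model over $\cO_{E,(\nu)}$. It spreads out to a neighborhood of $\nu$ in $\Spec\cO_E$. After shrinking the neighborhood, it agrees with the smooth model away from $\nu$.

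Gluing these finitely many models to the smooth one gives a regular complete model over $\cO_E$. If $F\ne\Q$, it is proper by Lemma \ref{proper}.
\end{proof}

\begin{remark}\label{coarse}
Our models are representable over $\cM_0$, and the automorphism group of every geometric point of $\cM_0$ is the group $\mu(E)$ of roots of unity in $E$. Conversely, $\mu(E)$ acts on every object of the moduli problems above. So each model is an \'etale gerbe over its coarse moduli space, which is therefore regular too.
\end{remark}

\end{document}
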